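# Moduli spaces of parabolic bundles are globally F-regular

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space of semistable parabolic vector bundles with fixed determinant on a smooth projective curve is globally F-regular. This holds for every curve, every rank, all parabolic data and every characteristic p > 0. It proves the Frobenius splitting conjecture of Mehta and Ramadas, and its strengthening by Sun and Zhou. The proof uses commuting Hecke operators built from the Cartier operator.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. A normal variety $X$ is *stably split along* an effective divisor $D$ if $\mathcal O_X\to F^e_*\mathcal O_X(D)$ splits for some $e>0$. It is *F-split* if this holds for $D=0$, and *globally F-regular* if it holds for every $D$.

Let $C$ be a smooth connected projective curve over $k$, let $L$ be a line bundle on $C$, and let $r\ge2$. Fix flag types and parabolic weights at a finite, possibly empty, set $I\subset C$. Let $\mathcal U$ be the projective moduli space of semistable parabolic bundles of rank $r$ and determinant $L$ [MS]. We assume it is nonempty.

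The best previous results that I know of are the following.

* Mehta and Ramadas [MR] proved F-splitting in rank two for a *generic* curve and $p\ge5$. They conjectured that, in rank two, $\mathcal U$ is F-split for every curve.
* Sun and Zhou [SZ1] conjectured that $\mathcal U$ is globally F-regular for every curve and every rank. They proved the characteristic zero analogue, that $\mathcal U$ is of globally F-regular *type*.
* Sun and Zhou [SZ2] proved F-splitting in rank $r$ for a *generic* curve, *generic* parabolic points and $p>3r$.

We prove both conjectures.

**Theorem A.** *The variety $\mathcal U$ is globally F-regular for every $p$, $C$, $r$ and $L$, and for every choice of parabolic points, flag types and weights.*

By [Sm, §4] and [SS, Theorem 1.1], this has the following immediate consequences.

**Corollary B.** *The variety $\mathcal U$ is F-split, strongly F-regular, Cohen–Macaulay and log Fano. For every nef line bundle $\mathcal N$ and every $i>0$, we have $H^i(\mathcal U,\mathcal N)=0$.*

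We also obtain the Verlinde formula in every characteristic.

**Corollary C.** *Suppose that $C$ has genus at least two and $I=\emptyset$. Let $\Theta$ be the theta bundle, the ample generator of $\operatorname{Pic}\mathcal U$ [Ho]. For every $\ell\ge0$, the number $h^0(\mathcal U,\Theta^\ell)$ is the same as in characteristic zero.*

### Method

The proofs in [MR, SZ2] deform a splitting from a nodal curve, so they reach only generic curves. We work on the given curve.

In §3 we define commuting Hecke operators on spaces of sections over the moduli stack, using the Cartier operator as integration. A joint eigenvalue determines effective divisors $D_1,\dots,D_r$ on $C$ and rational Frobenius splittings $u_1,\dots,u_{r-1}$ of $C$ (§§4–5). In §6 we add many auxiliary generic points and count dimensions. This produces an eigenvalue for which all multiplicities of $D_1$ are less than $p$. In §7 we use such an eigenvalue to prove that a variety of Hecke modifications dominating $\mathcal U$ is globally F-regular.

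The operators are modelled on those of the analytic Langlands correspondence [EFK], and Lemma 3.2 is a form of an isomorphism of Beilinson and Drinfeld [BD]. The residue conditions in §6 are Bethe ansatz equations; compare [Fr, MV, Va]. In rank two, the eigenvalues resemble Mochizuki's Hasse invariants of nilpotent indigenous bundles [Mo]. No results from these works are assumed. The final descent to $\mathcal U$ follows [SZ1].

Throughout, $K$ denotes an algebraically closed extension of $k$, and base change to $K$ is usually omitted from the notation.

## 2. The Cartier operator

Let $X\to S$ be smooth, with relative étale coordinates $t_1,\dots,t_d$. Define $\tau_{X/S}:\omega_{X/S}^{1-p}\to\mathcal O_X$ by
$$\tau_{X/S}\big(f\,(dt_1\wedge\dots\wedge dt_d)^{1-p}\big)=(-1)^d\,\partial_1^{p-1}\cdots\partial_d^{p-1}f .$$
This is the Cartier operator twisted by $\omega_{X/S}^{-p}$, so it is independent of the coordinates (cf. [BK, §1.3]). Its value at a point is the coefficient of $(t_1\cdots t_d)^{p-1}$ in coordinates centred there.

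The operator is linear over $\mathcal O_S$ and over $p$-th powers. It therefore extends to twists by vector bundles from $S$ and by $p$-th powers of line bundles. It commutes with base change and étale pullback. The formula gives two further rules.

* **Fubini.** For smooth maps $X\to X'\to S$, we have $\tau_{X/S}=\tau_{X'/S}\tau_{X/X'}$ on any section whose image under $\tau_{X/X'}$ comes from $X'$.
* **Adjunction.** On the smooth locus of a hypersurface $\{G=0\}\subset\mathbb A^d$, with residue form $\eta$, the function $\tau(f\eta^{1-p})$ is the restriction of $\tau_{\mathbb A^d}(G^{p-1}f\,(dt)^{1-p})$. To see this, take $G$ as a coordinate.

On a curve,
$$\tau\Big(\sum_j c_jz^j\,(dz)^{1-p}\Big)=\sum_l c_{pl+p-1}z^{pl}. \tag{2.1}$$
Thus $\tau(u)=1$ forces $c_{-1}=0$ and $c_{p-1}=1$ at every point. In particular:
$$\text{if }\tau(u)=1,\text{ then }u\text{ has no simple pole and no zero of order}\ge p. \tag{2.2}$$

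We use three known facts.

1. Smooth affine varieties and flag varieties are globally F-regular [Sm, LRT].
2. Global F-regularity passes to open subsets. It passes from $X$ to a normal variety $X'$ if there is a morphism $f:X\to X'$ with $f_*\mathcal O_X=\mathcal O_{X'}$ [SZ1, Lemma 2.3].
3. If $X$ is stably split along $D$ and $X\setminus D$ is globally F-regular, then so is $X$ [SS, Theorem 3.9].

**Lemma 2.1.** *Let $S$ be an affine space with coordinates $s_1,\dots,s_d$, and let $\pi:X\to S$ be a smooth morphism of varieties. Suppose that $\Psi\in H^0(X,\omega_{X/S}^{1-p})$ satisfies*
$$\tau_{X/S}(\Psi)=\pi^*\Delta,\qquad \Delta=s_1^{a_1}\cdots s_b^{a_b},\qquad a_j<p .$$
*Suppose there is a polynomial $c\notin(s_1,\dots,s_b)$ such that, over $S_c=\{c\ne0\}$, the map $\pi$ is an étale locally trivial bundle of products of flag varieties. Then $X$ is globally F-regular.*

*Proof.* Define $\Phi:F_*\mathcal O_X\to\mathcal O_X$ by $\Phi(f)=\tau_X(f\Psi(ds)^{1-p})^{1/p}$. Take $q=p^e>\deg c$. By Fubini, for a polynomial $G$,
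$$\Phi^e(\pi^*G)=\pi^*\operatorname{Tr}^e\big(\Delta^{(q-1)/(p-1)}G\big).$$
Here $\operatorname{Tr}^e$ sends $\prod s_j^{q-1}$ to $1$, and kills every monomial whose exponents are not all congruent to $-1$ modulo $q$.

Choose a monomial of $c$ not involving $s_1,\dots,s_b$. Since $a_j<p$, its product with $\Delta^{(q-1)/(p-1)}$ divides $\prod s_j^{q-1}$. Let $G$ be the quotient. Then $\Phi^e(\pi^*(Gc))$ is a nonzero constant. So $X$ is stably split along $\operatorname{div}(\pi^*c)$.

By fact 3 it remains to treat $X_c=\pi^{-1}(S_c)$. For an effective divisor $D$ on $X_c$, consider evaluation at $1$:
$$\pi_*\mathcal Hom(F^e_*\mathcal O(D),\mathcal O)\longrightarrow\mathcal O_{S_c}.$$
This map commutes with étale base change. The product of a smooth affine variety and flag varieties is globally F-regular, by facts 1 and 3. So the map is surjective for $e\gg0$. Since $S_c$ is affine, it is then surjective on global sections. ∎

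## 3. Hecke operators

### 3.1. Lattices and bundles

For $\lambda=(\lambda_1\ge\dots\ge\lambda_r)\in\mathbb Z^r$, let $\mathrm{Gr}^\lambda$ be the $GL_r(K[[z]])$-orbit of the lattice $z^\lambda K[[z]]^r$ in the affine Grassmannian. It is smooth of dimension $2\operatorname{ht}\lambda$, where
$$\operatorname{ht}\lambda=\tfrac12\sum_{b<c}(\lambda_b-\lambda_c).$$
Its closure is projective, with boundary of codimension at least two. Hence every function on $\mathrm{Gr}^\lambda$ is constant.

Let $\Lambda=\{\lambda\in\mathbb Z^r:\sum\lambda_b=0\}$, with dominant cone $\Lambda^+$ and simple roots $\alpha_1,\dots,\alpha_{r-1}$. We have $\operatorname{ht}\alpha_i=1$. For $0\le i\le r$ put
$$\lambda^{(i)}=(\underbrace{r-i,\dots,r-i}_{i},\underbrace{-i,\dots,-i}_{r-i}).$$
Then $\lambda^{(0)}=\lambda^{(r)}=0$, and for $\lambda\in\Lambda$,
$$r\lambda=\sum_i(\lambda_i-\lambda_{i+1})\lambda^{(i)}. \tag{3.1}$$

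Let $\mathcal B$ be the stack of rank $r$ bundles $E$ with an isomorphism $\det E\cong L$. It is smooth and irreducible. Let $\mathcal D$ be the line bundle $\mathcal D(E)=\det R\Gamma(C,E)^{-1}$. Since the determinant is fixed, $\mathcal D(E\otimes A)\cong\mathcal D(E)$ on $\mathcal B$ for every line bundle $A$ on $C$. We ignore signs in isomorphisms of determinant lines, since they disappear on taking $(p-1)$-st powers.

**Lemma 3.1.** *We have $H^0(\mathcal B,\mathcal O)=K$. If $O=K$ or $K[[\varepsilon]]$, the sections of any vector bundle on $\mathcal B_O$ form a finite free $O$-module.*

*Proof.* Fix $V\in\mathcal B$ and $x\in C$. A bundle on the affine curve $C\setminus x$ is determined by its rank and determinant, over any extension field. So the generic point of $\mathcal B$ is a modification of $V$ at $x$, and some map $\mathrm{Gr}^\lambda\to\mathcal B$ is dominant. Pullback of sections along it is injective. Sections of a vector bundle on $\mathrm{Gr}^\lambda_O$ form a finite torsion-free module, because the boundary has codimension at least two. ∎

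We now introduce coefficients. For an $r$-dimensional space $W$ and $\kappa\in\mathbb Z_{\ge0}^{r-1}$, let $S_\kappa(W)$ be the space of functions of $(\phi_1,\dots,\phi_r)\in(W^*)^r$ that are polynomials of multidegree $\kappa$ in
$$\xi_j=\phi_1\wedge\dots\wedge\phi_j\qquad(1\le j\le r-1).$$
This is a polynomial functor of degree $\sum j\kappa_j$. For $\kappa=(1,0,\dots,0)$ it is $W$. For $\kappa=\mathrm{st}:=(p-1,\dots,p-1)$ it is the Steinberg module.

Choose a weight $\kappa(a)$ for each $a\in I$. Choose a finite set $Y\subset C\setminus I$, and give its points the weight $(1,0,\dots,0)$. The points of $I\cup Y$ are called *marked*. Put
$$R(E)=\bigotimes_{a\in I\cup Y}S_{\kappa(a)}(E_a),\qquad M=H^0(\mathcal B,\mathcal D^{r(p-1)}\otimes R).$$

### 3.2. Operators from correspondences

A *correspondence* over a variety $S$ consists of:

* a smooth surjective representable map $\pi=(E,s):\mathcal X\to\mathcal B\times S$ of finite type, whose geometric fibres have only constant functions;
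* a map $E':\mathcal X\to\mathcal B$;
* an isomorphism $\mathcal D(E')^r\cong\mathcal D(E)^r\otimes\omega_\pi^{-1}\otimes\mathcal N$, where $\mathcal N$ is a line bundle on $S$.

The first condition gives $\pi_*\mathcal O=\mathcal O$. Given a map $\iota:R(E')\to R(E)$, the formula
$$H\psi=\tau_\pi\big(\iota\,\psi(E')\big)$$
therefore defines a section $H$ of $\operatorname{End}(M)\otimes\mathcal N^{p-1}$ on $S$. We allow $\iota$, and hence $H$, to have poles along divisors of $S$.

By Fubini, composition of correspondences gives composition of operators. Replacing $\mathcal X$ by an étale $\mathcal X'\to\mathcal X$ that is still a correspondence does not change the operator. By Lemma 3.1, changing the line bundle isomorphism multiplies $H$ by a unit on $S$.

For $\lambda\in\Lambda^+$, let $\mathcal H^\lambda\to\mathcal B\times C$ parametrize the modifications $E'$ of $E$ at $x$ of type $\lambda$. This means that there is an *adapted basis* $e_b$ of the completion $\widehat E_x$ such that the $z^{\lambda_b}e_b$ form a basis of $\widehat E'_x$, where $z$ is a coordinate at $x$. The fibres are copies of $\mathrm{Gr}^\lambda$.

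**Lemma 3.2.** *On $\mathcal H^\lambda$ there is a natural isomorphism, local at $x$ and defined over $\mathbb F_p$,*
$$\mathcal D(E')^r\otimes\mathcal D(E)^{-r}\cong\omega_\pi^{-1}\otimes\omega_C^{\operatorname{ht}\lambda}.$$

*Proof.* Choose $z$ and an adapted basis. The line $\mathcal D(E')\otimes\mathcal D(E)^{-1}$ is the relative determinant of the two lattices. It is generated by the wedge of the $z^je_b$ with $0\le j<\lambda_b$, divided by the wedge of those with $\lambda_b\le j<0$. The relative tangent space is $\mathfrak{gl}(\widehat E)/(\mathfrak{gl}(\widehat E)\cap\mathfrak{gl}(\widehat E'))$. It has the basis $z^je_{bc}$, where $0\le j<\lambda_b-\lambda_c$ and the $e_{bc}$ are matrix units. Together with $dz$, these give generators of both sides, which we identify.

The choices are permuted transitively by a group that acts on both lines through characters of a connected algebraic group. A maximal torus consists of the rescalings of the $e_b$ and of $z$, so it suffices to compare weights. Under rescaling $e_b$, both generators have weight $r\lambda_b$. Under rescaling $z$, the weights agree because
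$$r\sum_b\binom{\lambda_b}{2}=\sum_{b<c}\binom{\lambda_b-\lambda_c}{2}+\operatorname{ht}\lambda .$$
Adapted bases exist smooth-locally, so the identifications glue. ∎

For unmarked $x$ we have $R(E')=R(E)$. We obtain operators $H^\lambda_x$, which form a rational section $H^\lambda$ of $\operatorname{End}(M)\otimes\omega_C^{(p-1)\operatorname{ht}\lambda}$. For a marked point $a$, define a linear function on $\Lambda$ by
$$e_a(\lambda)=-\sum_j\kappa_j(a)\,(\lambda_{r-j+1}+\dots+\lambda_r).$$
Note that $e_a(\alpha_i)=\kappa_{r-i}(a)$.

**Lemma 3.3.** *The operators $H_x^\lambda$ commute, and $H^\lambda_xH^\mu_x=H_x^{\lambda+\mu}$. The section $H^\lambda$ is regular at unmarked points, and has a pole of order at most $e_a(\lambda)$ at a marked point $a$.*

*Proof.* Modifications at distinct points commute, and the isomorphism of Lemma 3.2 is local. So operators at distinct points commute.

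A modification of type $\lambda+\mu$ has an intermediate modification of type $\lambda$, with basis $z^{\lambda_b}e_b$. This is independent of the adapted basis. We get a map from $\mathcal H^{\lambda+\mu}$ to the composite correspondence. It matches the tangent bases and the generators in Lemma 3.2. Hence it is étale, and the product formula follows.

Finally, as $x\to a$, the map $\bigwedge^jE'_a\to\bigwedge^jE_a$ has order at least $\lambda_{r-j+1}+\dots+\lambda_r$. This gives the pole bound. ∎

Fix a coordinate $z$ at a marked point $a$, and trivialize $\omega_C$ by $dz$. Define the leading coefficient
$$\widetilde H^\lambda_a=\big((-z(x))^{e_a(\lambda)}H^\lambda_x\big)\big|_{x=a}.$$
It is the operator of the fibre of $\mathcal H^\lambda$ at $x=a$, with the following map $\iota$. If the columns of $g(z)$ form a basis of $\widehat E'_a$, then $\iota$ is induced on $S_{\kappa(a)}$ by the maps
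$$\Big(z^{-(\lambda_{r-j+1}+\dots+\lambda_r)}\textstyle\bigwedge^jg(z)\Big)\Big|_{z=0}. \tag{3.2}$$
This is immediate in an adapted basis.

## 4. Two local identities

**Proposition 4.1.** *If $\lambda\in\Lambda^+$ and $\lambda_i>\lambda_{i+1}$, then*
$$\tau_C\big(H^{p\lambda-\alpha_i}\big)=H^{p\lambda}.$$

The left side makes sense because $H^{p\lambda-\alpha_i}$ takes values in $\omega_C^{1-p}\otimes(\omega_C^{(p-1)\operatorname{ht}\lambda})^p$.

**Proposition 4.2.** *Let $2\le n\le r$ and $\theta_n=\alpha_{r-n+1}+\dots+\alpha_{r-1}$. If $\kappa_1(a)=\dots=\kappa_{n-1}(a)=p-1$, then*
$$\widetilde H_a^{\lambda^{(r-n)}+\theta_n}=\widetilde H_a^{\lambda^{(r-n)}}.$$

Both proofs compute $\tau$ on an orbit $\mathrm{Gr}^\mu$ near a smaller orbit $\mathrm{Gr}^\nu$.

### 4.1. The charts

Let $N_\nu$ be the affine space of upper unitriangular polynomial matrices $\mathbf n(z)$ with $\deg \mathbf n_{bc}<\nu_b-\nu_c$ for $b<c$. The map $\mathbf n\mapsto\mathbf nz^\nu$ is an étale chart of $\mathrm{Gr}^\nu$. Write $d\mathbf n$ for the coordinate volume form. In each of two cases we define an affine variety $\mathcal Z$, a form $\eta$, and a matrix $h(z)$ depending on a point of $\mathcal Z$.

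**Case 1.** Let $\mu=p\lambda$, $\nu=\mu-\alpha_i$ and $\ell=\mu_i-\mu_{i+1}$. Thus $\ell$ is a positive multiple of $p$. Let $\mathcal Z=\{vv'+w^\ell=0\}\subset\mathbb A^3$, with residue form $\eta$. Obtain $h$ from $z^\mu$ by replacing the block in positions $i,i+1$ with
$$z^{\mu_{i+1}}\begin{pmatrix}(z^\ell-w^\ell)/(z-w)&v\\ v'&z-w\end{pmatrix}.$$

**Case 2.** Let $\nu=\lambda^{(r-n)}$ and $\mu=\nu+\theta_n$. Let $\mathcal Z$ be the variety of $n\times n$ matrices $Z$ of trace zero and rank at most one. Then $\mathcal Z\setminus0$ is the complement of the zero section in $T^*\mathbb P^{n-1}$. Let $\eta$ be its canonical volume form, and put
$$h=z^\nu\operatorname{diag}(1_{r-n},\,1_n+Z/z).$$

In both cases $\mathcal Z$ is normal of dimension $2\operatorname{ht}(\mu-\nu)$. It is smooth away from $0$, and $\eta$ is nowhere zero there. The lattice spanned by the columns of $h$ has type $\nu$ at $0$ and type $\mu$ elsewhere. Put
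$$U=N_\nu\times\mathcal Z,\qquad U^\circ=N_\nu\times(\mathcal Z\setminus0),\qquad g=\mathbf nh.$$

*The map $g:U^\circ\to\mathrm{Gr}^\mu$ is étale.* Indeed, at the origin of $U$, the differential $g^{-1}dg$ sends the coordinate directions of $N_\nu$ to
$$z^{-j}e_{bc}\qquad(1\le j\le\nu_b-\nu_c).$$
In Case 1 it sends the directions $v,v',w$ to
$$z^{1-\ell}e_{i,i+1},\qquad z^{-1}e_{i+1,i},\qquad z^{-1}(e_{ii}-e_{i+1,i+1}).$$
In Case 2 it sends a direction $Z$ to $Z/z$ in the last block. These vectors are independent modulo $\mathfrak{gl}_r[[z]]$, so the map from $U$ to the affine Grassmannian is unramified at the origin.

The $\mathbb G_m$-action $g(z)\mapsto t^\nu g(z/t)$ gives every coordinate of $U$ a positive weight. For example, $v,v',w$ have weights $\ell-1,1,1$. Hence the map is unramified everywhere. Since $U^\circ$ and $\mathrm{Gr}^\mu$ are smooth of the same dimension, the claim follows.

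By Lemma 3.2, $(d\mathbf n\wedge\eta)^{-1}(dz)^{\operatorname{ht}\mu}$ gives a generator $\gamma$ of $\mathcal D(E')^r\otimes\mathcal D(E)^{-r}$ on $U^\circ$. By normality it extends to a generator on $U$. On $N_\nu\times0$ there is also the generator $\gamma_0$ given by $(d\mathbf n)^{-1}(dz)^{\operatorname{ht}\nu}$. Their ratio is a unit on an affine space and is defined over $\mathbb F_p$. Therefore
$$\gamma^{p-1}=\gamma_0^{p-1}\quad\text{on }N_\nu\times0. \tag{4.1}$$

### 4.2. Proof of Proposition 4.1

Fix a bundle $E$, an unmarked point $x$, an étale coordinate $z$ at $x$, and a local basis of $E$. Use Case 1. Consider the closed subscheme
$$U_0=\{v=v'=w^p=0\}=N_\nu\times\operatorname{Spec}K[w]/(w^p)\subset U .$$
On $U_0$ we have $z^p=(z-w)^p$, and hence $g=\mathbf n(z)(z-w)^\nu$. This is the family of modifications of type $\nu$ at the moving point $z=w$.

Lemma 3.2 for this family extends $\gamma_0$ to $U_0$. By naturality, $\gamma$ and $\gamma_0$ are homogeneous for the $\mathbb G_m$-action. Their ratio is a homogeneous unit in a positively graded ring, so it is constant. Thus (4.1) holds on all of $U_0$.

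For $\psi\in M$, write $\psi(E')=f\gamma^{p-1}$ on $U$. Here $f$ is a polynomial with values in the fixed space $\mathcal D(E)^{r(p-1)}\otimes R(E)$. By adjunction, the constant $(H_x^\mu\psi)(E)$ is the coefficient of $(\mathbf n\,vv'w)^{p-1}$ in
$$(vv'+w^\ell)^{p-1}f .$$
In this notation $\mathbf n$ stands for the product of the coordinates of $N_\nu$. Since $\ell\ge p$, this is the coefficient of $\mathbf n^{p-1}w^{p-1}$ in $f|_{U_0}$.

On the other hand, the coefficient of $\mathbf n^{p-1}$ in $f|_{U_0}$ is the Taylor expansion of $(H^\nu\psi)(E)$ at $x$, modulo $w^p$. Taking the coefficient of $w^{p-1}$ applies $\tau_C$ and evaluates at $x$. ∎

### 4.3. Proof of Proposition 4.2

Use Case 2. Fix $\psi$ and $E$. It suffices to evaluate both sides at a basis $\phi_1,\dots,\phi_r$ of $E_a^*$. Choose a local basis of $E$ with $\phi_j=e^*_{r+1-j}$, and put $\xi_j^0=e_r^*\wedge\dots\wedge e^*_{r+1-j}$.

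Trivialize $E'$ near $a$ by the columns of $g$, and write
$$\psi(E')=f(\mathbf n,Z;\xi_1,\dots,\xi_{r-1})\,\gamma^{p-1}.$$
The matrix $\mathbf n$ fixes every $\xi^0_j$. Since $\operatorname{rk}Z\le1$, we have $\bigwedge^j(1+Z/z)=1+Z/z$, where $Z$ acts on the right side as a derivation. By (3.2) and (4.1), the functions to which $\tau$ is applied are
$$f(\mathbf n,Z;\,Z\xi_1^0,\dots,Z\xi^0_{n-1},\xi^0_n,\dots,\xi^0_{r-1})\quad\text{for }\mu,$$
$$f(\mathbf n,0;\,\xi^0_1,\dots,\xi^0_{r-1})\quad\text{for }\nu .$$

The operator $G\mapsto\tau_{\mathcal Z}(G\eta^{1-p})$ lowers the degree in $Z$ by $(p-1)(n-1)$. The arguments $Z\xi_j^0$ already contribute exactly this degree. Since the final result is a constant, we may replace $f(\mathbf n,Z;\cdot)$ by $f(\mathbf n,0;\cdot)$.

The coefficient of $\xi_j^0$ in $Z\xi_j^0$ is the sum $J_j$ of the last $j$ diagonal entries of $Z$. Its other nonzero coordinates are, up to sign, entries strictly below the diagonal. A monomial involving one of those has nonzero weight under the diagonal torus. The torus preserves $\eta$, so such a monomial contributes zero. It remains to show that
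$$\tau_{\mathcal Z}\big((J_1\cdots J_{n-1})^{p-1}\eta^{1-p}\big)=1 .$$
Over the torus of $\mathbb P^{n-1}$, with coordinates $q_j$, we have $\eta=\pm\bigwedge_j (dq_j/q_j)\wedge dJ_j$. The section is therefore $\prod(q_jJ_j)^{p-1}(dq\wedge dJ)^{1-p}$, and $\tau$ sends it to $1$. ∎

## 5. Eigenvalues

A common eigenvector of the $H^\lambda_x$ in $M$ gives rational sections $\beta_\lambda$ of $\omega_C^{(p-1)\operatorname{ht}\lambda}$, with $\beta_{\lambda+\mu}=\beta_\lambda\beta_\mu$. We call the collection $\beta$ an *eigenvalue*. It is *nondegenerate* if no $\beta_\lambda$ is zero.

A nondegenerate eigenvalue extends multiplicatively to $\Lambda$. Define
$$u_i=\beta_{-\alpha_i}\quad(1\le i<r),\qquad D_i=\frac1r\Big(\operatorname{div}\beta_{\lambda^{(i)}}+\sum_{a\in I}e_a(\lambda^{(i)})\,a+iY\Big)\quad(0\le i\le r).$$
Each $u_i$ is a rational section of $\omega_C^{1-p}$. By Lemma 3.3, the $D_i$ are effective $\mathbb Q$-divisors. Write $d_i(t)$ for the multiplicity of $D_i$ at $t$. We have $D_0=0$ and $D_r=Y$. By (3.1),
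$$\operatorname{div}u_i=D_{i-1}-2D_i+D_{i+1}+\sum_{a\in I}\kappa_{r-i}(a)\,a. \tag{5.1}$$
Proposition 4.1 gives $\tau(\beta_\lambda^pu_i)=\beta_\lambda^p$ for $\lambda=\lambda^{(i)}$. Hence
$$\tau(u_i)=1. \tag{5.2}$$

**Lemma 5.1.** *Let $a\in I$.*

1. *If $\kappa(a)=\mathrm{st}$, then every eigenvalue is nondegenerate.*
2. *Let $\beta$ be nondegenerate and $1\le n\le r$. If $\kappa_1(a)=\dots=\kappa_{n-1}(a)=p-1$ and $d_{r-n}(a)=0$, then $d_i(a)=0$ for all $i\ge r-n$.*

*Proof.* (1) Proposition 4.2 with $n=r$ gives $\widetilde H_a^{\theta_r}=\mathrm{id}$. So $\beta_{\theta_r}\ne0$, and $\beta_{\lambda^{(1)}}\ne0$ by (3.1). If $\beta_{\lambda^{(i)}}\neq0$ and $i\le r-2$, then Proposition 4.1 gives $\beta_{p\lambda^{(i)}-\alpha_i}\ne0$. By (3.1) again, $\beta_{\lambda^{(i+1)}}\ne0$.

(2) We may assume $n\ge2$. By hypothesis, $\beta_{\lambda^{(r-n)}}$ attains its pole bound at $a$. By Proposition 4.2, so does $\beta_{\lambda^{(r-n)}+\theta_n}$. Therefore
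$$\sum_{r-n<i<r}\operatorname{ord}_au_i=e_a(\theta_n)=(n-1)(p-1).$$
By (2.2), each summand equals $p-1$. By (5.1), $d_i(a)$ is then an affine function of $i$ for $r-n\le i\le r$. It vanishes at both ends. ∎

### Modifications along a linear system

Let $A$ be a line bundle of large degree, trivialized at the marked points. Put $S=H^0(C,A^r)$ and $S^\times=S\setminus0$. Let $\mathcal X_A$ parametrize maps
$$\varphi:E'\to E\otimes A,\qquad E,E'\in\mathcal B,$$
such that $s=\det\varphi$ is nonzero and $\varphi$ has corank at most one at every point. Let $\pi=(E,s):\mathcal X_A\to\mathcal B\times S^\times$.

With $D=\operatorname{div}s=\sum n_xx$, the fibre of $\pi$ is the space of invertible quotients $Q$ of $(E\otimes A)|_D$. Thus $\pi$ is a Weil restriction of a projective bundle, and is smooth. Its fibres are $\prod_x\mathrm{Gr}^{(n_x,0,\dots,0)}$.

The Euler sequence identifies the relative tangent space with $\Gamma((E\otimes A)^*\otimes Q)/\Gamma(\mathcal O_D)$. For a vector bundle $\mathcal G$ on $D$ there is the standard isomorphism
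$$\det\Gamma(\mathcal G)\cong\operatorname{Nm}(\det\mathcal G)\otimes\det\Gamma(\mathcal O_D)^{\operatorname{rk}\mathcal G}.$$
Since $\det E=L$ and $\operatorname{Pic}S^\times=0$, we obtain
$$\omega_\pi^{-1}\cong\det\Gamma(Q)^r\cong\mathcal D(E')^r\otimes\mathcal D(E)^{-r}.$$
So $\mathcal X_A$ is a correspondence. With $\iota=R(\varphi)$, it defines operators $H_s\in\operatorname{End}(M)$ that depend polynomially on $s$. For $t\in C$, write $s(t)$ for the linear form on $S$ given by evaluation at $t$, defined up to a scalar.

**Proposition 5.2.** *Let $\beta$ be a nondegenerate eigenvalue. Then all $D_i$ are integral. Moreover, there are $0\ne\psi\in M$ and $c\in K^\times$ such that*
$$H_s\psi=c\prod_t s(t)^{d_1(t)}\,\psi\qquad\text{for all }s\in S.$$

*Proof.* A map with cyclic cokernel $Q$ and determinant $ss'$ factors uniquely into maps with determinants $s$ and $s'$, by means of the quotient $Q/sQ$. Hence the pullback of $\mathcal X_{A\otimes A'}$ under $(s,s')\mapsto ss'$ is open in the composite of $\mathcal X_A$ and $\mathcal X_{A'}$. Units on the base are constant, so
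$$H_sH_{s'}=c_{A,A'}H_{ss'},\qquad c_{A,A'}\in K^\times .$$
In particular, the $H_s$ for $s\in S$ commute, and $H_s^r$ is a fixed nonzero multiple of $H_{s^r}$.

Let $N=r\deg A$. Let $\widetilde S$ be a reduced irreducible component of
$$\{(s,x_1,\dots,x_N)\in S^\times\times C^N:\operatorname{div}s=\textstyle\sum x_j\}.$$
It is finite and surjective over $S^\times$. Over $\widetilde S$, compose the modifications of type $\lambda^{(1)}=(r-1,-1,\dots,-1)$ at $x_1,\dots,x_N$. The result is a subsheaf $E'\subset E(\sum x_j)$. Multiplication by $s$ turns it into a map $E'\to E\otimes A^r$ with determinant $s^r$. The open locus where the cokernel is cyclic is the correspondence defining $H_{s^r}$.

The functor $S_{\kappa(a)}$ has degree $e_a(\lambda^{(1)})$. So, locally on $\widetilde S$,
$$H_s^r=(\text{unit})\cdot\prod_{a\in I\cup Y}s(a)^{e_a(\lambda^{(1)})}\prod_{j=1}^NH^{\lambda^{(1)}}_{x_j}.$$
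For each $t$, the function $s(t)$ is a unit times the product of local equations of the divisors $\{x_j=t\}$. Thus the right side has the eigenvalue $(\text{unit})\cdot\prod_ts(t)^{rd_1(t)}$.

Now triangularize the commuting family $H_s$. Its diagonal entries are polynomials in $s$, and each has a common eigenvector. Since $\widetilde S$ is irreducible, one of these polynomials, say $\Delta$, has the property that
$$\Delta^r\Big/\prod_t s(t)^{rd_1(t)}$$
is a unit on $\widetilde S$. It is then a unit on $S^\times$, so it is constant.

The forms $s(t)$ are pairwise nonproportional. Unique factorization shows that $D_1$ is integral and gives the formula for $\Delta$. The other $D_i$ are integral by (5.1). ∎

## 6. An eigenvalue with small multiplicities

In this section $I\subset C(k)$ is nonempty. Fix $P\in I$.

**Theorem 6.1.** *Give every point of $I$ the weight $\mathrm{st}$. There are an algebraically closed field $K\supset k$, a finite set $Y\subset C(K)\setminus I$, and a nondegenerate eigenvalue with $d_1(t)<p$ for all $t$.*

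We first construct eigenvalues whose divisors are reduced, except for a part of bounded degree.

**Proposition 6.2.** *There are a finite set $Y_0\subset C(k)\setminus I$ and integers $b_1,\dots,b_r$ with the following property. For every $m\ge0$ there are $K$, $Y$ and a nondegenerate eigenvalue, with weight $\mathrm{st}$ on $I$, such that $D_i=B_i+T_i$ for effective divisors satisfying:*

1. *$\deg B_i=b_i$ and $B_r=Y_0$;*
2. *each $T_i$ is reduced, and $T_i\cap T_{i+1}=\emptyset$;*
3. *the sets $I$, $\bigcup\operatorname{supp}B_i$ and $\bigcup T_i$ are pairwise disjoint;*
4. *the points of $T_r$ are algebraically independent over $k$;*
5. *$\deg T_i=im$.*

### 6.1. Proof of Proposition 6.2

**Theta factors.** Choose a line bundle $A'$, integers $0\le j_a\le r$ for $a\in I$, and a finite set of points $Y'$, with
$$\chi(E\otimes A')=\sum j_a+|Y'|.$$
Trivialize $A'$ near these points. Choosing $j_a$ functionals at each $a$ and one at each $y\in Y'$ gives a map from $R\Gamma(E\otimes A')$ to a trivial bundle of the same rank. Its determinant is a section
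$$\vartheta\in H^0\Big(\mathcal B,\ \mathcal D\otimes\bigotimes_{a\in I}\textstyle\bigwedge^{j_a}E_a\otimes\bigotimes_{y\in Y'}E_y\Big).$$
We call $\vartheta$ a *theta factor*. The construction works in families of points, even when the points collide.

For any prescribed $j_a$, there is a nonzero theta factor with $Y'$ avoiding a given finite set. Indeed, fix $E$ and take $A'$ with $H^1(E\otimes A'(-I))=0$. Independent functionals at $I$ impose independent conditions on $H^0(E\otimes A')$. Now add points and functionals one at a time, each lowering the dimension of the common kernel, until the kernel is zero.

**The initial eigenvalue.** For each $j=0,\dots,r-1$, take $p-1$ nonzero theta factors with all $j_a=j$. Choose the sets $Y'$ disjoint from each other and from $I$, and let $Y_0$ be their union. The product $\psi$ of these $r(p-1)$ factors is a nonzero element of $M$, for $Y=Y_0$ and weight $\mathrm{st}$ on $I$.

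Let $\mathbb T$ be the polynomial algebra on the symbols $H_x^\lambda$, for $\lambda\in\Lambda^+$ and $x\in C(k)\setminus(I\cup Y_0)$. These points are Zariski dense over every extension of $k$. So an eigenvector of $\mathbb T$ gives an eigenvalue in the sense of §5. Say that the eigenvalue *occurs in $\psi$* if it has an eigenvector in $\mathbb T\psi$. Equivalently, its character kills the annihilator of $\psi$.

Choose an eigenvalue occurring in $\psi$. By Lemma 5.1 with $n=r$, it is nondegenerate and all $D_i$ avoid $I$. Taking $B_i=D_i$ and $T_i=0$ settles the case $m=0$ and defines the $b_i$.

**Passing from $m$ to $m+1$.** We perform $r$ steps, indexed by $n=1,\dots,r$. Let $\mathbf e_1,\dots,\mathbf e_{r-1}$ be the standard basis of $\mathbb Z^{r-1}$, and put $\mathbf e_0=\mathbf e_r=0$. Step $n$ changes $\kappa(P)$ from $\mathrm{st}-\mathbf e_{n-1}$ to $\mathrm{st}-\mathbf e_n$. It preserves conditions (1)–(4), and raises $\deg T_i$ by one exactly for $i>r-n$. After all $r$ steps, the weight is again $\mathrm{st}$ and $\deg T_i$ has increased by $i$.

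Throughout, $\psi$ is a product of theta factors, and our eigenvalue $\beta$ is nondegenerate and occurs in $\psi$. Step $n$ has three parts.

*Moving one functional away from $P$.* Choose a factor with $j_P=n$. For $n<r$, one exists because $\kappa_n(P)=p-1$. For $n=r$, take a factor with $j_P=0$, such as the one created in step 1, and replace $(A',j_P)$ by $(A'(P),r)$. Up to a scalar, this multiplies it by the $SL_r$-invariant function $\det(\phi_1,\dots,\phi_r)$ at $P$.

Let $O=\widehat{\mathcal O}_{C_K,P}=K[[\varepsilon]]$, and let $y\in C(O)$ be the tautological point. Its generic fibre is transcendental over $K$. In the chosen factor, replace $j_P$ by $n-1$ and add $y$ to $Y'$. Call the new product $\psi'$.

Set $\varepsilon=0$ in $\psi'$, and substitute $\phi_n$ for the functional at $y$. Up to a scalar, this recovers $\psi$, multiplied by $\det(\phi_1,\dots,\phi_r)$ if $n=r$. The substitution is an $SL_r$-equivariant map of coefficients, so it commutes with $\mathbb T$. Hence, if an element of $\mathbb T\otimes O$ kills $\psi'$, its reduction kills $\psi$.

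*Lifting the eigenvalue.* The $O$-algebra $(\mathbb T\otimes O)/\operatorname{Ann}\psi'$ is finite and torsion-free by Lemma 3.1. We have just shown that $\beta$ defines a maximal ideal of it. Choose a minimal prime inside this ideal. Embed the quotient in the valuation ring $O'$ of $K'=\overline{K((\varepsilon))}$.

This gives an eigenvalue $\beta'$ over $K'$ that occurs in $\psi'$. For $x\in C(k)\setminus(I\cup Y_0)$, the value $\beta'_\lambda(x)$ is integral and reduces to $\beta_\lambda(x)$. In particular, $\beta'$ is nondegenerate.

Some scalar multiple of $\beta'_\lambda$ extends over $O'$, within the pole bounds of Lemma 3.3, with nonzero reduction. Evaluating at a general $x$ shows that the scalar is a unit. So $\beta'_\lambda$ reduces to $\beta_\lambda$, and its divisor specializes to that of $\beta_\lambda$.

*The new divisors.* The change of weight adds $\lambda_{r-n+1}$ to $e_P(\lambda)$, and the new point $y$ specializes to $P$. By the definition of the $D_i$,
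$$D'_i\ \text{ specializes to }\ \begin{cases}D_i&(i\le r-n),\\ D_i+P&(i>r-n).\end{cases}$$
The $D_i'$ are effective and integral, by Proposition 5.2. So for $i>r-n$, the divisor $D'_i$ has exactly one point $t_i$ specializing to $P$. It has multiplicity one, and $t_r=y$. By Lemma 5.1(2), no $t_i$ equals $P$.

For $r-n<i<r$, consider the part of $\operatorname{div}u'_i$ supported at points other than $P$ that specialize to $P$. By (5.1) it is
$$t_{i-1}-2t_i+t_{i+1},$$
where the first term is omitted for $i=r-n+1$. Since $u'_i$ has no simple pole, ascending induction on $i$ gives $t_{i+1}\ne t_i$.

Let $B'_i$ be the part of $D_i'$ specializing to $B_i$, and let $T_i'$ be the rest. Points with distinct specializations are distinct, so conditions (1)–(4) still hold. This completes the step. ∎

### 6.2. Proof of Theorem 6.1

Take the eigenvalue of Proposition 6.2 with $m$ large, and put $B_0=T_0=0$. Set
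$$\Sigma=\Big(\bigcup_i\operatorname{supp}B_i\Big)\setminus Y_0,\qquad \Sigma^+=\Sigma\cup Y_0\cup I .$$
The size of $\Sigma^+$ is bounded independently of $m$. For $1\le i<r$, write
$$G_i=2B_i-B_{i-1}-B_{i+1}-(p-1)I=\sum_{t\in\Sigma^+}c_i(t)\,t.$$
By (5.1), $u_i$ is a section of
$$\mathcal N_i=\omega_C^{1-p}(2T_i-T_{i-1}+G_i)$$
with zero divisor $T_{i+1}$. Since $c_i(t)=-\operatorname{ord}_tu_i$, (2.2) gives
$$c_i(t)\ge1-p,\qquad\text{and so}\qquad\lceil c_i(t)/p\rceil\ge0. \tag{6.1}$$

By (2.1), the map $\tau^{1/p}$ sends sections with pole order at most $c$ onto functions with pole order at most $\lceil c/p\rceil$. We therefore have an exact sequence
$$0\to\mathcal K_i\to F_*\mathcal N_i\xrightarrow{\ \tau^{1/p}\ }\mathcal O_C\big(T_i+\lceil G_i/p\rceil\big)\to0 .$$
The bundle $\mathcal K_i$ has rank $p-1$. Since $\deg T_{i+1}-\deg T_i=m$,
$$\chi(\mathcal K_i)=m-\sum_{t\in\Sigma^+}\lceil c_i(t)/p\rceil. \tag{6.2}$$

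**Claim.** *For $m$ large, $H^1(\mathcal K_i)=0$ for all $i$.*

Put $\mathcal M=\omega_C^{-1}(-\Sigma^+)$. We have $G_i\ge-p\Sigma^+$ by (6.1). Hence $f\otimes\sigma\mapsto\sigma^p\,df$ defines a map
$$F_*\mathcal O(T_1)\otimes\mathcal M\to\mathcal K_1 .$$
It has rank $p-1$, so it is generically surjective.

For $i\ge2$, we show that $v\otimes\sigma\mapsto\sigma^p\,d(v/u_{i-1})$ defines a map
$$\mathcal K_{i-1}\otimes\mathcal M\to\mathcal K_i. \tag{6.3}$$
The function $f=v/u_{i-1}$ is a section of $\mathcal O(T_i)$, so $df$ has poles bounded by $2T_i$. At $t\in T_{i-1}$, the section $u_{i-1}$ has an exact double pole. In a coordinate $z$ at $t$, the coefficient of $z^{-1}$ vanishes in both $u_{i-1}$ and $v=fu_{i-1}$, by (2.1). This forces $df(t)=0$. Thus $\sigma^pdf$ lies in $\mathcal N_i$. It is killed by $\tau$, so (6.3) is well defined.

The map (6.3) is injective. Indeed, if $df=0$, then $f$ is a $p$-th power, and $0=\tau(v)=f\tau(u_{i-1})=f$. Its source and target have the same rank, so it is generically surjective.

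Composing these maps gives a generically surjective map
$$F_*\big(\mathcal O(T_1)\otimes\mathcal M^{pi}\big)\to\mathcal K_i .$$
We have $\deg T_1=m$, while $\deg\mathcal M$ is bounded. So the source has no $H^1$ for $m$ large, and the claim follows.

**The dimension count.** Let $K_i\subset K$ be the algebraic closure of the field generated over $k$ by the points of $\Sigma,T_1,\dots,T_i$. Then
$$\operatorname{trdeg}(K_1/k)\le|\Sigma|+m .$$
The section $u_i$ lies in the affine space $\{u\in H^0(\mathcal N_i):\tau(u)=1\}$. This space is defined over $K_i$ and has dimension $h^0(\mathcal K_i)$. Since $u_i$ determines $T_{i+1}$,
$$\operatorname{trdeg}(K_{i+1}/K_i)\le h^0(\mathcal K_i)=\chi(\mathcal K_i).$$
On the other hand, $\operatorname{trdeg}(K_r/k)\ge rm$ by conditions (4) and (5). Adding the inequalities and using (6.2), we obtain
$$\sum_{t\in\Sigma^+}\sum_{i=1}^{r-1}\lceil c_i(t)/p\rceil\le|\Sigma|. \tag{6.4}$$

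For $t\in\Sigma$, the sequence $d_0(t),\dots,d_r(t)$ is nonnegative, is not identically zero, and vanishes at both ends. It is therefore not convex, so some $c_i(t)$ is positive. Thus each $t\in\Sigma$ contributes at least one to (6.4). All terms are nonnegative by (6.1). So each $t\in\Sigma$ contributes exactly one, and all other points contribute zero.

For $t\in\Sigma\cup Y_0$, summation by parts gives
$$r\,d_1(t)=d_r(t)+\sum_{i=1}^{r-1}(r-i)\,c_i(t).$$
If $t\in\Sigma$, then $d_r(t)=0$, exactly one $c_i(t)$ is positive, and that one is at most $p$. Hence $d_1(t)\le p(r-1)/r<p$. If $t\in Y_0$, then $d_r(t)=1$ and all $c_i(t)\le0$, so $d_1(t)=0$. Every other point of $D_1$ lies in the reduced divisor $T_1$. ∎

## 7. Proofs of the main results

We prove a statement that does not involve a stability condition.

**Theorem 7.1.** *Let $\mathcal W$ be a nonempty quasi-compact open substack of the stack of bundles $E\in\mathcal B$ with flags of prescribed types at $I$. Let $f:\mathcal W\to\mathcal V$ be a morphism to a normal variety with $f_*\mathcal O=\mathcal O_{\mathcal V}$. Then $\mathcal V$ is globally F-regular.*

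Theorem A is the case where $\mathcal W$ is the semistable locus and $\mathcal V=\mathcal U$ is its GIT quotient.

*Proof.* By adding a point with the trivial flag, we may assume $I\ne\emptyset$. Choose $K$, $Y$ and $\beta$ as in Theorem 6.1.

The hypothesis on $f$ is preserved by extension to $K$. The conclusion descends from $K$ to $k$. Indeed, the splitting condition can be written with the relative Frobenius, which commutes with field extension, and a splitting over $K$ gives one over $k$ by applying a $k$-linear retraction $K\to k$. We may therefore work over $K$.

**Choices.** Fix a nonempty quasi-compact open substack $\mathcal B_0\subset\mathcal B$. Take $A$ of degree so large that:

* the linear forms $s(t)$ on $S=H^0(A^r)$, for $t\in\operatorname{supp}D_1$, are independent;
* some $s_0\in S$ vanishes on $\operatorname{supp}D_1$ and has reduced divisor;
* $H^1(\mathcal Hom(E',V\otimes A)(-x-x'))=0$ for all $E'$ in $\mathcal W$, all $V\in\mathcal B_0$ and all $x,x'\in C$.

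The second condition follows from Bertini's theorem, and the third from boundedness.

Let $\psi$ be the eigenvector of Proposition 5.2, so that $H_s\psi=\Delta(s)\psi$. Up to a nonzero scalar, $\Delta$ is a product of independent linear forms, each with exponent less than $p$. Since $\mathcal B_0$ is dense, there is $V\in\mathcal B_0$ with $\psi(V)\ne0$. Trivialize the line $\mathcal D(V)$, and choose a functional $\rho$ on $R(V)$ with $\rho(\psi(V))=1$.

Let $X_0$ be the fibre of $\mathcal X_A$ over $V$. It is a smooth variety parametrizing maps $\varphi:E'\to V\otimes A$. Let $X\to X_0$ be the bundle of full flags in the spaces $E'_a$, for $a\in I$.

**The variety $X$ is globally F-regular.** On the full flag variety $Fl$, the Steinberg module is $\mathrm{St}=H^0(Fl,\omega^{(1-p)/2})$. Multiplication followed by $\tau$ is a perfect $SL_r$-invariant pairing
$$\mathrm{St}\otimes\mathrm{St}\to H^0(Fl,\omega^{1-p})\to K;$$
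see [BK, §2.3].

On $X_0$, the section $\psi(E')$ takes values in $\omega_{X_0/S}^{1-p}\otimes R(E')$, and $\rho\circ R(\varphi)$ is a section of $R(E')^*$. Use the pairing to identify each dual Steinberg factor of $R(E')^*$ with a Steinberg factor. Now combine the two sections by contracting the factors at $Y$ and multiplying the Steinberg factors at $I$. This gives $\Psi\in H^0(X,\omega_{X/S}^{1-p})$ with
$$\tau_{X/X_0}(\Psi)=\rho\big(R(\varphi)\psi(E')\big).$$
By Fubini and the definition of $H_s$,
$$\tau_{X/S}(\Psi)=\rho\big((H_s\psi)(V)\big)=\Delta(s).$$

Choose a polynomial $c$ with $c(s_0)\ne0$ that vanishes at $0$ and at all sections with nonreduced divisor. It does not lie in the ideal generated by the linear factors of $\Delta$. Over $S_c$, the family $X_0$ is étale locally trivial, with fibre $(\mathbb P^{r-1})^{r\deg A}$.

By Lemma 5.1, $D_1$ avoids $I$. For $\deg A$ large we may therefore also arrange that $s_0$ is nonzero on $I$, and multiply $c$ by $\prod_{a\in I}s(a)$. Then $\varphi$ identifies $E'_a$ with $V_a$ over $S_c$. So $X$ is étale locally trivial over $S_c$, with fibre $(\mathbb P^{r-1})^{r\deg A}\times Fl^{|I|}$. Lemma 2.1 shows that $X$ is globally F-regular.

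**Descent.** Let $\widetilde{\mathcal W}\to\mathcal W$ be the bundle of refinements to full flags. Let $X'\subset X$ be the open subset where $E'$, with its flags, lies in $\widetilde{\mathcal W}$. Then $X'$ is open in the total space of the vector bundle over $\widetilde{\mathcal W}$ with fibre $\operatorname{Hom}(E',V\otimes A)$.

Its complement has codimension at least two in each fibre. Indeed, evaluation at any two distinct points is surjective. Having corank at least two at a given point is a condition of codimension four, so having it somewhere has codimension at least three. The condition $\det\varphi=0$ implies the vanishing of the determinant at two fixed points, which has codimension two.

Thus $\mathcal O_{X'}$ has the same direct image on $\widetilde{\mathcal W}$ as the structure sheaf of this vector bundle. Restriction to the zero section shows that $\mathcal O_{\widetilde{\mathcal W}}$ is a direct summand of that direct image. Pushing forward to $\mathcal W$ and then to $\mathcal V$, we find that the composite $f':X'\to\mathcal V$ has a split map
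$$\mathcal O_{\mathcal V}\to f'_*\mathcal O_{X'} .$$
The descent statement [SZ1, Lemma 2.3] holds in this generality: if this map splits, $X'$ is globally F-regular and $\mathcal V$ is normal, then $\mathcal V$ is globally F-regular. Since $X'$ is open in $X$, the theorem follows. ∎

*Proof of Corollary C.* Add one parabolic point, with a one-dimensional quotient as flag and a sufficiently small positive weight. For this weight, semistability and stability coincide. So the parabolic moduli space $\mathcal U'$ is smooth and projective.

Forgetting the flag gives a morphism $f:\mathcal U'\to\mathcal U$. It is a $\mathbb P^{r-1}$-bundle over the nonempty stable locus, and $\mathcal U$ is normal. Hence $f_*\mathcal O=\mathcal O$. Since $f^*\Theta^\ell$ is nef, Corollary B gives
$$h^0(\mathcal U,\Theta^\ell)=h^0(\mathcal U',f^*\Theta^\ell),\qquad H^i(\mathcal U',f^*\Theta^\ell)=0\quad(i>0).$$

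Lift $C$, $L$ and the point to the ring of Witt vectors of $k$. The relative stack of stable parabolic bundles is a $\mu_r$-gerbe over a smooth projective lift of $\mathcal U'$, by GIT over this base [Se]. The line bundle $f^*\Theta^\ell$ lifts, because it is the descent of a power of $\mathcal D$ on which $\mu_r$ acts trivially.

By cohomology and base change, its $h^0$ is the same on the special and generic fibres. On the generic fibre it again equals $h^0(\mathcal U,\Theta^\ell)$. ∎
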